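# Exact minimax and adaptation rates for isotonic regression on lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We close the gaps between the known upper and lower bounds for isotonic regression on a $d$-dimensional lattice. For monotone functions with bounded range, we determine the minimax $\ell_q$ risk for every lattice shape, range and $q\ge1$. In particular, the bivariate mean squared rate is exactly $n^{-1/2}$, and the block estimator attains it. For monotone functions with $K\ge2$ rectangular pieces, we show that the minimax rate is $(K/n)\log\log(16n/K)$ in every dimension. A linear program attains this rate without knowing $K$. For Gaussian noise, one estimator attains all the mean squared rates simultaneously. We also prove a conjecture of Gao and Wellner on the entropy of monotone functions.

## 1. Introduction

Let $V=\prod_{j=1}^d\{1,\dots,n_j\}$ and $n=|V|$. We observe
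$$y_x=f(x)+\xi_x,\qquad x\in V,$$
with independent centred $\xi_x$. Condition $(M_p)$ means $\mathbb E|\xi_x|^p\le\sigma^p$ for all $x$. Gaussian noise means $\xi_x\sim N(0,\sigma^2)$.

"Monotone" means nondecreasing in each coordinate. A *box* is a set $[a,b]=\{x:a\le x\le b\}$ of lattice points. We write $\bar y_A$ for the average over $A$, $\|\cdot\|$ for the unnormalised Euclidean norm, and
$$R_q(\hat f,f)=\frac1n\sum_{x\in V}\mathbb E|\hat f(x)-f(x)|^q .$$

A *block estimator* [FLN, DZ] is any $\hat f$ with
$$\max_{u\le x}\min_{v\ge x}\bar y_{[u,v]}\le \hat f(x)\le\min_{v\ge x}\max_{u\le x}\bar y_{[u,v]}.$$

Let $\mathcal F(\Delta)$ be the class of monotone $f$ with $\max f-\min f\le\sigma\Delta$. Let $\Theta_K$ be the class of monotone $f$ that are constant on each box of some partition of $V$ into at most $K$ boxes.

### 1.1 Best previous results

**Bounded range.** For cubic lattices with $d\ge2$ and $\Delta=\sigma=1$, the minimax value of $R_2$ is at least of order $n^{-1/d}$. Least squares attains this up to a factor $\log^4n$ [CGS, HWCS], later improved to $\log^{5/2}n$ [PS].

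Deng and Zhang [DZ, Theorems 2 and 3] proved that block estimators attain $n^{-1/d}$ for $d\ge3$ and $n^{-1/2}\log n$ for $d=2$. In general their bounds lose a logarithm at the critical exponents $q=1+2/s$, $1\le s\le d$, and need not match their lower bound when $\Delta$ is small. For $d=2$ and Gaussian noise, Haar thresholding combined with the weak-$\ell_1$ theorem of [CDPX] gives $(\log n/n)^{1/2}$. I know of no better earlier bound.

**Piecewise constant functions.** On $\Theta_K$, [DZ, Theorem 4] gives $R_2\lesssim\sigma^2(K/n)\log^d(en/K)$. For Gaussian noise, model selection over all partitions gives $\sigma^2(K/n)\log(en)$ [BM]. For $d=2$ that rate is attainable in polynomial time [CG]. The exact rate was known for $d=1$, where Gao, Han and Zhang [GHZ] showed that it is $\sigma^2(K/n)\log\log(16n/K)$ for $K\ge2$.

**Variable selection.** On nearly cubic lattices, [DZ, Theorem 5] attains the oracle mean squared rate up to polylogarithmic factors.

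**Entropy.** At $p=d/(d-1)$, Gao and Wellner [GW, Theorem 1.1] bounded the $L^p$ metric and bracketing entropies of bounded monotone functions between $c\varepsilon^{-d}$ and $C\varepsilon^{-d}\log^d(1/\varepsilon)$. They conjectured that the logarithm is unnecessary. They proved this for metric entropy when $d\ge3$.

### 1.2 New results

For a box $Q$ with side lengths $l_1,\dots,l_d$, put $N_Q=\max_jl_j$ and $M_Q(N)=\prod_j\max(1,l_j/N)$ for real $N\ge1$. Define
$$\mathfrak r_q(Q,\Delta)=|Q|^{-q/2}\vee\sup\Big\{M^{-q/2}\min\Big(1,\frac{\Delta\sqrt M}{N}\Big):\ 1\le N\le N_Q,\ M=M_Q(N),\ \Delta\sqrt M\ge1\Big\},$$
with $\sup\emptyset=0$. For $Q=V$ this is the lower bound of [DZ, Proposition 1], reparametrised. It is nondecreasing in $\Delta$. For a cubic lattice with $d\ge2$,
$$\mathfrak r_2(V,\Delta)=n^{-1}\vee\min\{1,\ \Delta n^{-1/d},\ \Delta^{2-2/d}n^{-1/d}\}.$$

**Theorem 1.** Let $q\ge1$ and assume $(M_{q\vee2})$. Let $f$ be monotone and let $\hat f$ be a block estimator. The following hold with constants depending only on $q,d$.

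(a) For every box $Q=[a,b]\subseteq V$ with side lengths $l_j$ and $f(b)-f(a)\le\sigma\Delta$,
$$\sum_{x\in Q}\mathbb E|\hat f(x)-f(x)|^q\le C\sigma^q\Big\{|Q|\,\mathfrak r_q(Q,\Delta)+\prod_{j=1}^d\sum_{i=1}^{l_j}i^{-q/2}\Big\}.$$

(b) Let $\hat f^\Delta$ be $\hat f$ clipped to $[\bar y_V-\sigma\Delta,\bar y_V+\sigma\Delta]$. Then $R_q(\hat f^\Delta,f)\le C\sigma^q\mathfrak r_q(V,\Delta)$ for all $f\in\mathcal F(\Delta)$.

(c) For Gaussian noise, every lattice and every $\Delta\ge0$,
$$\inf_{\tilde f}\sup_{f\in\mathcal F(\Delta)}R_q(\tilde f,f)\asymp\sigma^q\,\mathfrak r_q(V,\Delta).$$

Part (a) has the same estimator and hypotheses as [DZ, Theorems 2 and 3]. It replaces their logarithmic factors $\Lambda_s$ and $\Lambda^{(match)}$ by $1$, and it removes the lower restriction on $\Delta$ from their minimax comparison.

**Theorem 2.** (a) Assume $(M_p)$ with known $p>2$ and $\sigma$. The polynomial-time estimator $\hat f^{\rm LP}$ of Section 4.1 satisfies, for every $f:V\to\mathbb R$,
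$$\mathbb E\|\hat f^{\rm LP}-f\|^2\le C_{d,p}\inf_{\mathcal P,g}\Big\{\|f-g\|^2+\sigma^2\sum_{B\in\mathcal P}\log\log(16|B|)\Big\}.$$
The infimum is over all partitions $\mathcal P$ of $V$ into boxes and all monotone $g$ that are constant on each box of $\mathcal P$.

(b) For Gaussian noise, every lattice and $2\le K\le n$,
$$\inf_{\tilde f}\sup_{f\in\Theta_K}R_2(\tilde f,f)\asymp_d\sigma^2\frac Kn\log\log\frac{16n}K .$$

(c) For Gaussian noise, every block estimator has $R_2(\hat f,0)\ge c_d\,\sigma^2n^{-1}\prod_j\log(en_j)$.

Part (c) shows that a different estimator is needed for (b).

For nonempty $S\subseteq\{1,\dots,d\}$, put $V_S=\prod_{j\in S}\{1,\dots,n_j\}$, $n_S=|V_S|$ and $\sigma_S=\sigma\sqrt{n_S/n}$. Let $\mathcal F_S(\Delta)$ consist of the monotone functions that depend only on $x_S$ and have range at most $\sigma_S\Delta$. For Gaussian noise, the averages over the other coordinates are sufficient. So by Theorem 1(c), the minimax value of $R_2$ on $\mathcal F_S(\Delta)$ is of order $\sigma_S^2\mathfrak r_2(V_S,\Delta)$.

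**Theorem 3.** For Gaussian noise with known $\sigma$, one randomised polynomial-time estimator attains the minimax value of $R_2$, up to a factor $C_d$, simultaneously on every $\mathcal F_S(\Delta)$ and every $\Theta_K$, $1\le K\le n$.

**Theorem 4.** Let $d\ge2$ and $p=d/(d-1)$. The class of monotone functions $[0,1]^d\to[0,1]$ has $L^p$ metric and bracketing entropies of order $\varepsilon^{-d}$ as $\varepsilon\to0$.

We treat lattice designs only and do not optimise constants. In the proofs we take $\sigma=1$. For $\mathbf i\in\mathbb N_0^d$ we write $|\mathbf i|=\sum_ji_j$.

## 2. Two lemmas

The first lemma sums a count over all scales at the cost of a single scale. This is what removes the logarithm in Theorems 1 and 4. Counting along diagonal lines, one scale at a time, is already in [DZ].

**Lemma 1.** Let $F:[0,\infty)^d\to[0,W]$ be monotone. Let $s_0,\dots,s_{k^*}>0$ satisfy $s_{k+1}\ge\sqrt2\,s_k$. With $\mathbf1=(1,\dots,1)$, put
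$$E_k=\{z\in[0,1)^d:F(z+2^{-k}\mathbf1)-F(z)>2s_k\}.$$
Then $\sum_{k}2^ks_k\operatorname{vol}(E_k)\le7dW$.

*Proof.* Write $z=w+t\mathbf1$ with $t=\min_jz_j$. Then $w$ lies on one of the $d$ lower faces of the unit cube, and on each face this change of variables has Jacobian $1$.

Fix $w$. Call an interval $[i2^{-k},(i+1)2^{-k}]$, with $i\ge0$ and $0\le k\le k^*$, *heavy* if $t\mapsto F(w+t\mathbf1)$ increases by more than $s_k$ across it. Let $H_k(w)$ be the number of heavy intervals of level $k$.

Every heavy interval contains a minimal heavy interval. The minimal ones have disjoint interiors, so their thresholds sum to at most $W$. The thresholds of all dyadic intervals containing a given interval of level $k$ sum to at most $s_k/(1-2^{-1/2})\le3.5\,s_k$. Hence
$$\sum_ks_kH_k(w)\le3.5\,W.$$

If $w+t\mathbf1\in E_k$, then $t$ lies in a heavy interval of level $k$ or in the left neighbour of one. Such $t$ have measure at most $2^{1-k}H_k(w)$. Integrating over $w$ gives the claim. ∎

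Write $\xi(A)=\sum_{x\in A}\xi_x$. Under $(M_p)$ with $p\ge2$, the multiparameter Doob inequality (see [DZ, Lemma 2]) and Rosenthal's inequality give
$$\Big\|\max_{u'\le u\le v}|\xi([u,v])|\Big\|_{L^p}\le\Big(\frac p{p-1}\Big)^d\|\xi([u',v])\|_{L^p}\le C|[u',v]|^{1/2}.\tag{1}$$

**Lemma 2.** Assume $(M_p)$ with $p\ge2$. Let $x\le v$, $m=|[x,v]|$ and $\lambda>0$. Then
$$\Big\|\max_{u\le x}|\bar\xi_{[u,v]}|\Big\|_{L^p}\le Cm^{-1/2},\tag{2}$$
$$\mathbb E\max_{u\le x}\big(|\bar\xi_{[u,v]}|-\lambda|[u,v]|^{-1/2}\big)_+^2\le C\lambda^{2-p}/m.\tag{3}$$
The same bounds hold with the order on $V$ reversed.

*Proof.* For $\mathbf i\in\mathbb N_0^d$, let $Z_{\mathbf i}$ be the maximum of $|\xi([u,v])|/|[u,v]|^{1/2}$ over those $u$ with
$$2^{i_j}\le\frac{v_j-u_j+1}{v_j-x_j+1}<2^{i_j+1}\quad\text{for all }j.$$
An empty maximum is $0$. These boxes have at least $2^{|\mathbf i|}m$ points. They lie in one box with upper corner $v$ and at most $2^{|\mathbf i|+d}m$ points. So $\|Z_{\mathbf i}\|_{L^p}\le C$ by (1).

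The maxima in (2) and (3) are at most
$$\sum_{\mathbf i}(2^{|\mathbf i|}m)^{-1/2}Z_{\mathbf i}\qquad\text{and}\qquad\Big(\sum_{\mathbf i}(2^{|\mathbf i|}m)^{-1/2}(Z_{\mathbf i}-\lambda)_+\Big)^2,$$
respectively. Apply Minkowski's inequality and $(Z-\lambda)_+^2\le\lambda^{2-p}Z^p$. ∎

## 3. Proof of Theorem 1

For $x\in Q=[a,b]$ define
$$\rho_+(x)=\min_{x\le v\le b}\{f(v)-f(x)+|[x,v]|^{-1/2}\},\qquad \rho_-(x)=\min_{a\le u\le x}\{f(x)-f(u)+|[u,x]|^{-1/2}\}.$$
For every $v\ge x$ we have $\hat f(x)\le f(v)+\max_{u\le x}|\bar\xi_{[u,v]}|$, and there is a symmetric lower bound. As in [DZ], (2) therefore gives
$$\mathbb E|\hat f(x)-f(x)|^q\le C\{\rho_+(x)^q+\rho_-(x)^q\}.\tag{4}$$

Put $\tau_\pm=\min(\rho_\pm,\Delta)$. We claim that
$$\frac1{|Q|}\sum_{x\in Q}\tau_\pm(x)^q\le C\mathfrak r,\qquad\text{where }\mathfrak r=\mathfrak r_q(Q,\Delta).\tag{5}$$

**Proof of (5).** By symmetry consider $\tau_+$. Set $s_k=M_Q(2^k)^{-1/2}$, so that $s_0=|Q|^{-1/2}$. If $\Delta<s_0$, then (5) is immediate.

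Otherwise let $k^*$ be the largest $k$ with $2^k\le N_Q$ and $s_k\le\Delta$. We have $s_{k+1}\le2^{d/2}s_k$ for all $k$, and $s_{k+1}\ge\sqrt2s_k$ for $k<k^*$. Either $s_{k^*+1}=1$ or $s_{k^*+1}>\Delta$. Since $\rho_+\le1$, it follows that $\tau_+\le s_{k^*+1}$.

Let $p_k$ be the proportion of $x\in Q$ with $\tau_+(x)>3s_k$. Then
$$\frac1{|Q|}\sum_{x\in Q}\tau_+(x)^q\le Cs_0^q+C\sum_{k\le k^*}s_k^qp_k.\tag{6}$$

For $z\in[0,1)^d$ let $x(z)_j=a_j+\lfloor l_jz_j\rfloor$ and $F(z)=f(x(z))-f(a)$. Put $F=2\Delta$ on the rest of $[0,\infty)^d$. Then $F$ is monotone, and for $z\in[0,1)^d$,
$$\tau_+(x(z))\le F(z+2^{-k}\mathbf1)-F(z)+s_k .$$
Indeed, if $z+2^{-k}\mathbf1\notin[0,1)^d$, the right side is at least $\Delta$. Otherwise take $v=x(z+2^{-k}\mathbf1)$ in the definition of $\rho_+$, and note that
$$|[x(z),v]|\ge\prod_j(\lfloor l_j2^{-k}\rfloor+1)\ge M_Q(2^k).$$
Thus $p_k\le\operatorname{vol}(E_k)$, and Lemma 1 gives
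$$\sum_{k\le k^*}2^ks_kp_k\le14d\Delta.\tag{7}$$

By the definition of $\mathfrak r$, we have $s_k^q\min\{1,\Delta/(2^ks_k)\}\le\mathfrak r$ for $k\le k^*$. Split the sum in (6) into two parts.

- If $2^ks_k\le\Delta$, then $s_k^q\le\mathfrak r$. These $s_k^q$ grow geometrically, so they sum to at most $C\mathfrak r$.
- If $2^ks_k>\Delta$, then $s_k^qp_k\le\mathfrak r\,2^ks_kp_k/\Delta$. By (7), these terms sum to at most $14d\,\mathfrak r$.

Since $s_0^q\le\mathfrak r$, this proves (5).

**Part (a).** Taking $v=b$ shows that $\rho_+(x)\le\tau_+(x)+|[x,b]|^{-1/2}$. Similarly $\rho_-(x)\le\tau_-(x)+|[a,x]|^{-1/2}$. Sum (4) over $Q$ and use (5).

**Part (b).** Take $Q=V$. The interval $[\bar f_V-\Delta,\bar f_V+\Delta]$ contains $f(x)$, and the clipping interval is its translate by $\bar\xi_V$. Hence
$$|\hat f^\Delta(x)-f(x)|\le\min\{|\hat f(x)-f(x)|,2\Delta\}+|\bar\xi_V|.$$
By (4), the $q$-th moment of the right side is at most $C\{\tau_+(x)^q+\tau_-(x)^q+n^{-q/2}\}$. Apply (5).

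**Part (c).** The upper bound is (b). The lower bound is [DZ, Proposition 1], whose argument we recall in our notation. Constant functions give the term $n^{-q/2}$.

Fix an admissible pair $N,M$. Cut axis $j$ into $\min(n_j,\lceil N\rceil)$ nearly equal intervals. The resulting cells have size $\asymp_d M$. Group the cells into layers by the sum of their indices. There are at most $2dN$ layers.

Choose the $\lfloor\Delta\sqrt M\rfloor$ layers containing the most cells, or all layers if there are fewer. They contain a proportion at least $c\min(1,\Delta\sqrt M/N)$ of the cells. On each cell, let $\sqrt Mf$ equal the number of chosen layers strictly below it, plus an independent fair bit if its own layer is chosen.

Every such $f$ lies in $\mathcal F(\Delta)$. Each bit is observed with bounded signal-to-noise ratio. So the Bayes risk is at least $cM^{-q/2}$ at each point of each chosen cell. ∎

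## 4. Proof of Theorem 2

### 4.1 The estimator

Half of the data produces a band for $f$. The other half fits a fractional partition by constants clipped to that band. The band is in the spirit of multiscale confidence bands [D], and the penalty is modelled on [GHZ].

We may assume $2<p\le4$. Put
$$\ell(m)=\log(em),\qquad\beta=\frac{d+1}{p-2},\qquad\psi(m)=\frac{\ell(m)^\beta}{\sqrt m},\qquad\operatorname{pen}(R)=A\log\log(16|R|),$$
where $A=A(d,p)\ge1$ is fixed in Step 4 below.

Split $V$ into $V_0$ and $V_1$ by the parity of the coordinate sum. Every box with at least two points has at least a third of its points in each class. We define the estimator on $V_1$. On $V_0$, exchange the roles of the two classes.

**The band.** For a box $R$ let $T_R^\pm=\bar y_{R\cap V_0}\pm\psi(|R|)$ if $|R|\ge2$, and $T_R^\pm=\pm\infty$ if $|R|=1$. For $x\in V_1$ set
$$L(x)=\max_{u\le x}\min_{v\ge x}T^-_{[u,v]},\qquad U(x)=\max_{u\le x}\min_{v\ge x}T^+_{[u,v]}.$$
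Then $L\le U$, $L<\infty$ and $U>-\infty$. Let $\pi_x(c)$ be the real number $c$ clipped to $[L(x),U(x)]$.

**The local fits.** For each box $R\subseteq V$ let $c_R$ minimise
$$\sum_{x\in R\cap V_1}(y_x-\pi_x(c))^2 ,$$
and let $\operatorname{cost}(R)$ be the minimum. This function of $c$ is continuous, nonnegative and piecewise quadratic with at most $2|R|+1$ pieces, so the minimum is attained.

**The linear program.** Choose weights $w_R\ge0$ minimising
$$\sum_Rw_R\{\operatorname{cost}(R)+\operatorname{pen}(R)\}\qquad\text{subject to}\qquad\sum_{R\ni x}w_R=1\quad(x\in V).$$
Ties are broken by a fixed measurable rule. Set
$$\hat f^{\rm LP}(x)=\sum_{R\ni x}w_R\,\pi_x(c_R).$$
There are at most $n^2$ boxes, so all steps take polynomial time.

### 4.2 A maximal inequality

The following lemma uses offset symmetrisation, as in [LRS].

**Lemma 3.** Let $D\subset\mathbb Z^d$ be finite. For $x\in D$ let $\theta_x:\mathbb R\to[-F_x,F_x]$ be continuous and nondecreasing. Let $\zeta_x$ be independent, with $\mathbb E\zeta_x^2\le1$ and $|\zeta_x|F_x\le1$.

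Let $\mathcal H$ be the set of functions $h(x)=1_R(x)\theta_x(c)$ on $D$, with $R$ a box in $\mathbb Z^d$ and $c\in\mathbb R$. Put $r^2=\sum_x\zeta_x^2F_x^2$. Then for $z\ge1$,
$$\mathbb E\Big(\sup_{h\in\mathcal H}\sum_{x\in D}\big\{2(\zeta_x-\mathbb E\zeta_x)h(x)-\tfrac12h(x)^2\big\}-z\Big)_+\le C_d\,e^{-c_dz}\,\mathbb E\min(r^2,r^4).$$

*Proof.* **Symmetrisation.** Put $u_x=\zeta_xh(x)\in[-1,1]$ and $\varphi(u)=2u+u^2/4$. Since $\mathbb Eu_x^2\le h(x)^2$, each summand is at most
$$\varphi(u_x)-\mathbb E\varphi(u_x)-\tfrac14(u_x^2+\mathbb Eu_x^2).$$
Let $u'_x$ be formed from an independent copy $\zeta'$, and let $\epsilon_x$ be independent random signs. Apply Jensen's inequality and exchange $\zeta_x$ with $\zeta_x'$ whenever $\epsilon_x=-1$. The left side of the lemma is then at most
$$\mathbb E\Big(\sup_h\sum_x\big\{\epsilon_x(\varphi(u_x)-\varphi(u_x'))-\tfrac14u_x^2-\tfrac14u_x'^2\big\}-z\Big)_+ .$$
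Split the supremum into its $\zeta$ part and its $\zeta'$ part, which have the same law. By convexity, the last display is at most
$$\mathbb E\Big(\sup_h\sum_x\big\{2\epsilon_x\varphi(u_x)-\tfrac12u_x^2\big\}-z\Big)_+ .$$
On $[-1,1]$ the function $2\varphi$ is increasing, and $|2\varphi(u)|\le5|u|$. So this is at most $\mathbb E(Z-z)_+$, where
$$Z=\sup_{t\in\mathcal T}\{\langle\epsilon,t\rangle-\|t\|^2/50\},\qquad\mathcal T=\big\{(2\varphi(\zeta_xh(x)))_{x\in D}:h\in\mathcal H\big\}.$$
From now on condition on $\zeta$. We may assume $r>0$. The set $\mathcal T$ contains $0$ and lies in the ball of radius $5r$ about $0$.

**Covering.** Elements of $\mathcal T$ have coordinates $1_R(x)\chi_x(c)$, where $\chi_x(c)=2\varphi(\zeta_x\theta_x(c))$. Put
$$J_0(c)=\sum_x\zeta_xF_x\chi_x(c),\qquad J_j(s)=\sum_{x:\,x_j\le s}\zeta_x^2F_x^2\quad(1\le j\le d).$$
Each summand of $J_0$ is nondecreasing in $c$, and $|\chi_x|\le5|\zeta_x|F_x$. Hence
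$$\|\chi(c)-\chi(c')\|^2\le10\,|J_0(c)-J_0(c')|.$$
For $R=[a,b]$ and $R'=[a',b']$ we also have
$$\sum_{x\in D\cap(R\triangle R')}\zeta_x^2F_x^2\le\sum_{j=1}^d\big\{|J_j(a_j-1)-J_j(a_j'-1)|+|J_j(b_j)-J_j(b_j')|\big\}.$$
So squared distances in $\mathcal T$ are at most $C$ times the sup-distance between the vectors
$$\big(J_0(c),(J_j(a_j-1),J_j(b_j))_{j\le d}\big)\in[-5r^2,5r^2]^{2d+1}.$$
Therefore, for $0<\kappa\le1$, the set $\mathcal T$ splits into at most $(C/\kappa)^{4d+2}$ sets of diameter at most $\kappa r$.

Dudley's inequality in tail form [V, Theorem 8.1.6] now gives the following. If $\mathcal T'\subseteq\mathcal T$ has diameter at most $\varrho\le10r$, then with probability at least $1-2e^{-s^2}$,
$$\sup_{t,t'\in\mathcal T'}\langle\epsilon,t-t'\rangle\le C\varrho\big(\sqrt{\log(Cr/\varrho)}+s\big).\tag{8}$$

**The case $r\le1$.** Apply (8) to $\mathcal T$ with $\varrho=10r$. For $s\ge1$ we have $s^2/r^2\ge(s+r^{-2})/2$, so
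$$\mathbb P(Z>s)\le Ce^{-cs^2/r^2}\le C'r^4e^{-c's}.$$

**The case $r>1$.** Split $\mathcal T$ into at most $(Cr)^{4d+2}$ sets $\mathcal T_i$ of diameter at most $1$, and pick $t_i\in\mathcal T_i$. For $t\in\mathcal T_i$ we have $\|t\|^2\ge\|t_i\|^2/2-1$. Hence
$$Z\le1+\max_i\{\langle\epsilon,t_i\rangle-\|t_i\|^2/100\}+\max_i\sup_{t\in\mathcal T_i}\langle\epsilon,t-t_i\rangle.$$
By Chernoff's bound with parameter $1/50$, each term of the first maximum exceeds $s$ with probability at most $e^{-s/50}$. With (8) and a union bound, this gives $\mathbb P(Z>s)\le(er)^{C_1}e^{-cs}$ for some $C_1\ge2$. A probability is at most its own $(2/C_1)$-th power, so
$$\mathbb P(Z>s)\le e^2r^2e^{-c's}.$$

In both cases, integrate over $s\ge z$ and then average over $\zeta$. ∎

### 4.3 Proof of part (a)

Fix $\mathcal P$ and $g$, and put $K=|\mathcal P|$ and $\delta=f-g$. By symmetry it suffices to bound the error on $V_1$. Constants depend only on $d,p$.

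Let $\delta^*(x)=\max_{R\ni x}|R|^{-1}\sum_{x'\in R}|\delta(x')|$, where $R$ ranges over boxes in $V$. This is dominated by a composition of $d$ one-dimensional Hardy–Littlewood maximal operators. Hence $\|\delta^*\|\le C\|\delta\|$.

For $x\in[a,b]\in\mathcal P$ put $m_x=\min(|[a,x]|,|[x,b]|)$. Let $\nu(m)=m^{-1}\ell(m)^{-d-1}$. Dyadic grouping gives
$$\sum_{k_1,\dots,k_d\ge1}\nu(k_1\cdots k_d)\le C\sum_{\mathbf i\in\mathbb N_0^d}(1+|\mathbf i|)^{-d-1}<\infty.$$
Consequently,
$$\mathcal E:=K+\sum_{x\in V}\{\delta^*(x)^2+\nu(m_x)\}\le C(\|\delta\|^2+K).\tag{9}$$

**Step 1: properties of the band.** Let $x\in V_1$ lie in $[a,b]\in\mathcal P$. By definition,
$$\min_{v\ge x}T^+_{[a,v]}\le U(x)\le\max_{u\le x}T^+_{[u,b]},\qquad\min_{v\ge x}T^-_{[a,v]}\le L(x)\le\max_{u\le x}T^-_{[u,b]}.\tag{10}$$
We use four facts.

- We have $g\ge g(x)$ on $[a,v]$ and $g\le g(x)$ on $[u,b]$.
- If $x\in R$ and $|R|\ge2$, then $|\bar\delta_{R\cap V_0}|\le3\delta^*(x)$.
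- If $|R|\ge2$, then $|\bar\xi_{R\cap V_0}|\le3|\xi(R\cap V_0)|/|R|$. So we may apply Lemma 2 to $\xi1_{V_0}$.
- If $m'\ge m$, then $\psi(m')\le C\psi(m)$.

Suppose $m_x\ge2$, and put
$$F_x=\sup_c|\pi_x(c)-g(x)|=\max\{U(x)-g(x),\ g(x)-L(x)\}.$$
The upper bound on $U$ and the lower bound on $L$ in (10), together with (2), give
$$F_x\le3\delta^*(x)+F^0_x,\qquad\|F_x^0\|_{L^p}\le C\psi(m_x).\tag{11}$$
Here $F_x^0\ge0$ depends only on the noise on $V_0$.

For all $x\in V_1$ put $h^*(x)=\pi_x(g(x))-g(x)$. Thus
$$|h^*(x)|=(g(x)-U(x))_++(L(x)-g(x))_+ .$$
The lower bound on $U$ in (10) gives
$$(g(x)-U(x))_+\le3\delta^*(x)+\max_{v\ge x,\ v\ne a}\big(|\bar\xi_{[a,v]\cap V_0}|-\psi(|[a,v]|)\big)_+ ,$$
where an empty maximum is $0$. Apply (3) with $m=|[a,x]|$ and $\lambda=\ell(m)^\beta/3$. Since $\beta(p-2)=d+1$, the last maximum has second moment at most $C\nu(m)\le C\nu(m_x)$. The term involving $L$ is handled in the same way. Therefore
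$$\mathbb E\|h^*\|^2\le C\mathcal E.\tag{12}$$

**Step 2: the basic inequality.** Put $h_R(x)=1_R(x)\{\pi_x(c_R)-g(x)\}$ for $x\in V_1$. Extend $h_R$ and $h^*$ by zero on $V_0$. Let $H=\sum_Rw_R\|h_R\|^2$. By Jensen's inequality,
$$\sum_{x\in V_1}(\hat f^{\rm LP}(x)-g(x))^2\le H.$$

The indicator of $\mathcal P$ is feasible for the linear program. For $B\in\mathcal P$, we can bound $\operatorname{cost}(B)$ by taking $c$ to be the value of $g$ on $B$. Expanding the squares gives
$$\sum_Rw_R\{\|h_R\|^2-2\langle\xi+\delta,h_R\rangle+\operatorname{pen}(R)\}\le\|h^*\|^2-2\langle\xi+\delta,h^*\rangle+\sum_{B\in\mathcal P}\operatorname{pen}(B).$$
The vector $h^*$ depends only on the data on $V_0$ and is supported on $V_1$, so $\mathbb E\langle\xi,h^*\rangle=0$. The constraints give $2\sum_Rw_R\langle\delta,h_R\rangle\le H/4+4\|\delta\|^2$. Hence
$$\tfrac14\mathbb EH\le\mathbb E\,\Xi+2\mathbb E\|h^*\|^2+5\|\delta\|^2+\sum_{B\in\mathcal P}\operatorname{pen}(B),\tag{13}$$
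where
$$\Xi=\sum_Rw_R\{2\langle\xi,h_R\rangle-\tfrac12\|h_R\|^2-\operatorname{pen}(R)\}.$$
By (9), (12), (13) and $\log\log16>1$, it remains to prove $\mathbb E\,\Xi\le C\mathcal E$.

**Step 3: truncation.** Let $\mathbb E_0$ denote expectation given the data on $V_0$. These data determine the set
$$G=\{x\in V_1:m_x\ge2,\ F_x\le1\}.$$
For $x\in G$ put $\zeta_x=\xi_x1\{|\xi_x|F_x\le1\}$ and $\eta_x=\xi_x-\zeta_x$. Define
$$X(h)=\sum_{x\in G}\{2(\zeta_x-\mathbb E_0\zeta_x)h(x)-\tfrac12h(x)^2\}.$$
Outside $G$, use $2\xi h-h^2/2\le2\xi^2$. On $G$, use $|h_R(x)|\le F_x$ and $\mathbb E_0\zeta_x+\mathbb E_0\eta_x=0$. This gives
$$\Xi\le2\sum_{x\in V_1\setminus G}\xi_x^2+2\sum_{x\in G}F_x|\eta_x-\mathbb E_0\eta_x|+\sum_Rw_R\{X(h_R)-\operatorname{pen}(R)\}.\tag{14}$$

At most $2K$ points have $m_x=1$, and $F_x\mathbb E_0|\eta_x|\le F_x^p$ on $G$. So the first two terms of (14) have expectation at most
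$$4K+4\sum_{x\in V_1,\ m_x\ge2}\mathbb E\min(F_x,1)^p\le4K+C\sum_x\{\delta^*(x)^2+\psi(m_x)^p\}\le C\mathcal E .$$
Here we used (11), and $\psi^p\le C\nu$, which holds because $p>2$.

**Step 4: summing over boxes.** Say that $R$ has *type* $\mathbf i\in\mathbb N_0^d$ if its $j$-th side length lies in $[2^{i_j},2^{i_j+1})$ for each $j$. Such a box contains a point of $\prod_j2^{i_j}\mathbb Z$. Call the smallest such point its *anchor*.

The boxes with type $\mathbf i$ and anchor $o$ all contain $o$, so their weights sum to at most $1$. They all lie in
$$D=D(\mathbf i,o)=\{x\in V:|x_j-o_j|<2^{i_j+1}\text{ for all }j\}.$$
We have $|D|\le4^d2^{|\mathbf i|}$. For fixed $\mathbf i$, each point lies in at most $4^d$ of the sets $D(\mathbf i,o)$. Boxes of type $\mathbf i$ have penalty at least $z_{\mathbf i}=A\log\log(16\cdot2^{|\mathbf i|})\ge1$.

Apply Lemma 3 conditionally on the data on $V_0$, with index set $D\cap G$ and $\theta_x=\pi_x-g(x)$. The last term of (14) then has expectation at most
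$$C\sum_{\mathbf i}e^{-c_dz_{\mathbf i}}\sum_o\mathbb E\min(r_D^2,r_D^4),\qquad r_D^2=\sum_{x\in D\cap G}\zeta_x^2F_x^2.\tag{15}$$

By (11), $r_D^2\le r_1^2+r_2^2$, where, with all sums over $x\in D\cap V_1$,
$$r_1^2=18\sum\xi_x^2\delta^*(x)^2+2\sum_{2\le m_x\le|D|^2}\xi_x^2(F_x^0)^2,\qquad r_2^2=2\sum_{m_x>|D|^2}\xi_x^2(F_x^0)^2 .$$
Since $2<p\le4$,
$$\min(r_D^2,r_D^4)\le2r_1^2+4r_2^p.$$

For $x\in V_1$, the variables $\xi_x$ and $F_x^0$ are independent. Since $\psi^2=\ell^{2\beta+d+1}\nu$,
$$\mathbb Er_1^2\le C(1+|\mathbf i|)^{2\beta+d+1}\sum_{x\in D}\{\delta^*(x)^2+\nu(m_x)\}.$$
By Hölder's inequality,
$$\mathbb Er_2^p\le C|D|^{p/2-1}\sum_{x\in D,\ m_x>|D|^2}\psi(m_x)^p\le C\sum_{x\in D}m_x^{-1-(p-2)/4}\ell(m_x)^{\beta p}\le C\sum_{x\in D}\nu(m_x).$$

By the bounded overlap of the sets $D(\mathbf i,o)$, expression (15) is at most
$$C\mathcal E\sum_{\mathbf i\in\mathbb N_0^d}\big((4+|\mathbf i|)\log2\big)^{-c_dA}(1+|\mathbf i|)^{2\beta+d+1}.$$
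Choose $A\ge1$ with $c_dA\ge2\beta+2d+2$. The series then converges, so $\mathbb E\,\Xi\le C\mathcal E$. ∎

### 4.4 Proof of parts (b) and (c)

**Part (b).** The upper bound follows from (a), because $t\mapsto\log\log(16t)$ is concave on $[1,\infty)$ and $k\mapsto k\log\log(16n/k)$ is increasing on $[1,n]$.

For the lower bound we use [GHZ, Theorem 2.2]. It states that, with Gaussian noise and $2\le k\le m$, the minimax total squared error over nondecreasing sequences of length $m$ with at most $k$ pieces is at least $c\sigma^2k\log\log(16m/k)$.

Suppose $K\ge4d$, and order $V$ lexicographically. A sequence that is nondecreasing in this order is monotone on $V$. Each lexicographic interval is a disjoint union of at most $2d$ boxes. So $\Theta_K$ contains all such sequences with at most $k=\lfloor K/(2d)\rfloor\ge2$ pieces, and the bound follows.

Suppose $2\le K<4d$. Use two-piece functions of the longest coordinate, whose length is $N_V\ge\max(2,n^{1/d})$. Averaging over the other coordinates reduces the problem to one dimension. The total squared error is therefore at least $c\log\log(8N_V)\ge c_d\log\log(16n)$, which suffices.

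**Part (c).** Take $x$ with $k_j:=n_j-x_j+1\le\lceil n_j/2\rceil$ for all $j$. Put $u_j=x_j-k_j+1\ge1$ and $m=\prod_jk_j$. Then $|[u,x]|=m$, and $|[u,v]|\le2^dm$ for all $v\ge x$.

By (1) with the order reversed, $Y=\max_{v\ge x}|\xi([u,v]\setminus[u,x])|$ satisfies $\mathbb EY^2\le Cm$. It is independent of $\xi([u,x])\sim N(0,m)$. So with probability at least $c_d$ we have $\xi([u,x])\ge Y+\sqrt m$. On that event,
$$\hat f(x)\ge\min_{v\ge x}\bar\xi_{[u,v]}\ge2^{-d}m^{-1/2}.$$
Thus $\mathbb E\hat f(x)^2\ge c/\prod_jk_j$. Summing over these $x$ proves the claim. ∎

## 5. Proof of Theorem 3

We use standard Gaussian sample splitting. Draw an independent $z\sim N(0,I)$, and put $y'=y+z$ and $y''=y-z$. These are independent observations of $f$ with noise variance $2$.

**Candidates.** From $y'$ build the following candidates $f_\alpha$, with integer labels $j_\alpha$.

- The estimator $\hat f^{\rm LP}$, run with $p=4$ and noise bound $2$, has label $0$.
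- For each nonempty $S$, average $y'$ over the coordinates outside $S$. This gives data on $V_S$ with noise level $\sqrt2\sigma_S$. For each integer $0\le j\le3\log_2n_S$, apply the estimator of Theorem 1(b) to these data with $\Delta_j=2^{j/2}n_S^{-1/2}$. Give it label $j$.
- For each $S$, the averaged data themselves have label $\lfloor3\log_2n_S\rfloor+1$.

Functions on $V_S$ are regarded as functions on $V$. Each label is used at most $2^d$ times.

**Selection.** Let $\hat\alpha$ minimise $\|y''-f_\alpha\|^2+j_\alpha$. Fix $\alpha_0$ and condition on $y'$. For suitable standard normal variables $Z_\alpha$,
$$2\langle y''-f,f_\alpha-f_{\alpha_0}\rangle\le\tfrac14\|f_\alpha-f_{\alpha_0}\|^2+8Z_\alpha^2\le\tfrac12\|f_\alpha-f\|^2+\tfrac12\|f_{\alpha_0}-f\|^2+8Z_\alpha^2.$$
Also $\sum_\alpha\mathbb E(8Z_\alpha^2-j_\alpha)_+\le C_d$. Comparing the criterion at $\hat\alpha$ and at $\alpha_0$ gives
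$$\mathbb E\|f_{\hat\alpha}-f\|^2\le3\,\mathbb E\|f_{\alpha_0}-f\|^2+2j_{\alpha_0}+C_d.\tag{16}$$
With Theorem 2, this settles $\Theta_K$ for $K\ge2$.

Now let $f\in\mathcal F_S(\Delta)$. The case $\Delta=0$ covers $\Theta_1$. We must bound (16) by $Cn_S\mathfrak r_2(V_S,\Delta)$, and we note that $n_S\mathfrak r_2\ge1$.

If $\Delta>n_S$, then $\mathfrak r_2(V_S,\Delta)=1$, and the averaged data suffice.

Otherwise take the largest $j$ with $\Delta_j\le\Delta$, or $j=0$ if there is none. Then $\Delta\le\sqrt2\Delta_j$, so Theorem 1(b) bounds this candidate's total squared error by $Cn_S\mathfrak r_2(V_S,\Delta_j)$. This is at most $Cn_S\mathfrak r_2(V_S,\Delta)$, by monotonicity in $\Delta$ and because $\mathfrak r_2(V_S,\Delta_0)=1/n_S$.

It remains to bound the label. Take $N=2^{j/(3d)}$, so that $N\le n_S^{1/d}\le N_{V_S}$. Then $M=M_{V_S}(N)$ lies between $n_S/N^d$ and $n_S/N$. Thus $\Delta_j^2M\ge2^j/N^d\ge N^2$, and
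$$n_S\,\mathfrak r_2(V_S,\Delta_j)\ge n_S/M\ge N\ge c_d\,j .$$
So the label is absorbed in (16). ∎

## 6. Proof of Theorem 4

The lower bound $c\varepsilon^{-d}$ is in [GW, Theorem 1.1]. It suffices to bound the bracketing entropy from above. As in [GW] we use adaptive dyadic partitions, but we count their cells with Lemma 1.

**Counting cubes.** Let $F:[0,1]^d\to[0,1]$ be monotone. For $\eta>0$ put $s_k=\eta2^{k(d-1)}$. For a closed dyadic cube $Q$ of side $2^{-k}$, write $s(Q)=s_k$ and $\omega(Q)=\sup_QF-\inf_QF$. Call $Q$ *heavy* if $\omega(Q)>2s(Q)$. The parent of a heavy cube is heavy. Let $H_k$ be the number of heavy cubes of level $k$. It vanishes for large $k$.

Apply Lemma 1 to $z\mapsto F(\Pi(2z-\mathbf1))$, where $\Pi$ is the coordinatewise projection onto $[0,1]^d$. Let $Q$ be heavy of level $k$, and suppose $2z-\mathbf1\in\operatorname{int}Q-2^{-k}\mathbf1$. Then $2z-\mathbf1$ lies below all of $Q$, and $2(z+2^{-k}\mathbf1)-\mathbf1$ lies above all of $Q$. So $z\in E_k$.

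It follows that $\operatorname{vol}(E_k)\ge2^{-(k+1)d}H_k$, and Lemma 1 gives
$$\sum_kH_k\le C/\eta.$$
Apply this bound with $2^j\eta$ in place of $\eta$, and sum over $j\ge0$. We obtain
$$\sum_{Q\text{ heavy}}\Big(1+\log_2\frac{\omega(Q)}{s(Q)}\Big)\le\frac C\eta.\tag{17}$$

**The bracket.** Let $\eta\le1$. Form the tree consisting of $[0,1]^d$ and all children of heavy cubes. It has at most $C/\eta$ nodes, and its leaves tile $[0,1]^d$. For each node put
$$\alpha(Q)=s(Q)\Big\lfloor\frac{\inf_QF}{s(Q)}\Big\rfloor .$$
On a leaf $Q$ we have $\alpha(Q)\le F\le\alpha(Q)+3s(Q)$. Use these bounds in the interiors of the leaves, and the bounds $0,1$ on their boundaries.

Since $(d-1)p=d$, a leaf of level $k$ contributes $2^{-kd}(3s_k)^p=(3\eta)^p$ to the $p$-th power of the bracket's width. So the width is at most $C\eta^{(p-1)/p}=C\eta^{1/d}$.

**Counting brackets.** One bit per node describes the tree. The value of $\alpha$ at the root has at most $1+1/\eta$ possibilities. If $Q'$ is a child of a heavy cube $Q$, then
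$$\frac{\alpha(Q')}{s(Q')}-\Big\lfloor\frac{\alpha(Q)}{s(Q')}\Big\rfloor$$
is an integer between $0$ and $2+\omega(Q)/s(Q)$. Together with $\alpha(Q)$, it determines $\alpha(Q')$.

Encode each such integer $i$ by a prefix code of length $O(\log(2+i))$. By (17), the whole bracket is described by at most $C/\eta$ bits. Hence $e^{C/\eta}$ brackets of width $C\eta^{1/d}$ cover the class. Take $\eta=c\varepsilon^d$. ∎

## References

- [BM] L. Birgé and P. Massart. Gaussian model selection. *J. Eur. Math. Soc.* 3 (2001).
- [CDPX] A. Cohen, R. DeVore, P. Petrushev and H. Xu. Nonlinear approximation and the space $BV(\mathbb R^2)$. *Amer. J. Math.* 121 (1999).
- [CG] S. Chatterjee and S. Goswami. Adaptive estimation of multivariate piecewise polynomials and bounded variation functions by optimal decision trees. *Ann. Statist.* 49 (2021). arXiv:1911.11562.
- [CGS] S. Chatterjee, A. Guntuboyina and B. Sen. On matrix estimation under monotonicity constraints. *Bernoulli* 24 (2018). arXiv:1506.03430.
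- [D] L. Dümbgen. Optimal confidence bands for shape-restricted curves. *Bernoulli* 9 (2003).
- [DZ] H. Deng and C.-H. Zhang. Isotonic regression in multi-dimensional spaces and graphs. *Ann. Statist.* 48 (2020). arXiv:1812.08944.
- [FLN] K. Fokianos, A. Leucht and M. H. Neumann. On integrated $L^1$ convergence rate of an isotonic regression estimator for multivariate observations. *IEEE Trans. Inform. Theory* 66 (2020).
- [GHZ] C. Gao, F. Han and C.-H. Zhang. On estimation of isotonic piecewise constant signals. *Ann. Statist.* 48 (2020). arXiv:1705.06386.
- [GW] F. Gao and J. A. Wellner. Entropy estimate for high-dimensional monotonic functions. *J. Multivariate Anal.* 98 (2007). arXiv:math/0512641.
- [HWCS] Q. Han, T. Wang, S. Chatterjee and R. J. Samworth. Isotonic regression in general dimensions. *Ann. Statist.* 47 (2019). arXiv:1708.09468.
- [LRS] T. Liang, A. Rakhlin and K. Sridharan. Learning with square loss: localization through offset Rademacher complexity. *COLT* (2015).
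- [PS] A. Pananjady and R. J. Samworth. Isotonic regression with unknown permutations: statistics, computation and adaptation. *Ann. Statist.* 50 (2022). arXiv:2009.02609.
- [V] R. Vershynin. *High-Dimensional Probability.* Cambridge University Press, 2018.
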